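# Collapsing $G_2$-Manifolds, Cubic Fields and Cusps of Moduli Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact simply connected 7-manifolds with holonomy $G_2$ and Betti numbers $b_2=0$, $b_3=4$, and we describe an entire end of their moduli spaces. The end is parametrized by a half-line times a 2-torus, and the torus is a plane modulo units of a totally real cubic field. Adding this torus at infinity compactifies the end in the manner of Odaka and Oshima: the boundary parametrizes the Gromov–Hausdorff limits, which are flat orbifolds $T^3/\{\pm1\}$. The monodromy around the end is diagonalizable and of infinite order. Although simply connected and Ricci-flat, the manifolds carry three vector fields that become parallel at the scale of the diameter.

## 1. Introduction

### 1.1 Background

Odaka and Oshima [OO] proposed that moduli spaces of Ricci-flat metrics have explicit compactifications whose boundary points are the collapsed limits. For K3 surfaces they used a Satake compactification. One of its strata, $\mathcal M_{\rm K3}(b_1)$, is the space of flat 3-tori $T$ up to scale, and it parametrizes the orbifolds $T/\{\pm1\}$. Foscolo [Fos] had constructed K3 metrics converging to such orbifolds. Sun and Zhang [SZ] later classified all limits of K3 metrics, and Ouyang and Tian [OT] proved the conjecture of [OO] for K3 surfaces.

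This picture rests on Yau's theorem and the Torelli theorem, which say in advance which metrics exist. For holonomy $G_2$ neither is available. The moduli space is known only locally [J], and little is known about its boundary [HM, Lan]. The gluing constructions of [J, Kov, CHNP, JK] produce open sets near degenerate limits. As far as we know, none of them has been shown to fill out an end of a moduli space. That would require uniform control as the building blocks range over their own moduli, which are usually not compact.

Here we construct $G_2$-manifolds for which these moduli are compact, by Dirichlet's unit theorem.

The local model comes from string theory. It is the lift of a type IIA orientifold with flux on a nilmanifold [KMPT, KSTT]; see [Sch] for the Calabi–Yau case. Andriolo, Shiu, Triendl, Van Riet, Venken and Zoccarato [AST] predicted that such models give compact $G_2$-manifolds once Atiyah–Hitchin spaces are inserted, and gave a heuristic count of moduli. Their basic example has the rational eigenvalue ratio $(1:1:-2)$, where ours are cubic irrationalities.

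The gluing follows the pattern of [Fos], and the deformation to a torsion-free structure uses Joyce's method [J]. Circle collapse of noncompact $G_2$-manifolds is studied in [FHN1, FHN2]. Atiyah–Hitchin spaces are glued along tori in [NK] to construct nearly Kähler and nearly parallel $G_2$-structures. Infinite monodromy on a $G_2$-manifold was found earlier by Thakar [Th].

### 1.2 Outline of this paper

Fix $D\in\{1,2,4,6,7\}$. The polynomial
$$t(t-4)^2-D$$
defines a totally real cubic field. Its discriminant is $229, 404, 592, 564, 469$ respectively.

Let $\mathfrak a\simeq\mathbb R^2$ be the space of traceless diagonal $3\times3$ matrices. In §2 we attach to the polynomial a lattice $A_0\mathbb Z^3\subset\mathbb R^3$ and a group of units $U\simeq\mathbb Z^2$, which acts cocompactly on $\mathfrak a$ by translations. Sections 3 to 5 prove the following.

**Theorem I** (= Theorem 5.3). *There is a compact simply connected 7-manifold $M$ with $b_2(M)=0$ and $b_3(M)=4$, carrying a continuous family of metrics $\tilde g_{L,\tau}$ with holonomy $G_2$. The parameters are $L>L_0$ and $\tau\in\mathfrak a$.*

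Let $\mathcal M$ be the space of all holonomy $G_2$ metrics on $M$, modulo diffeomorphisms and scaling. Let ${\it CMet}_1$ be the space of compact metric spaces of diameter one, with the Gromov–Hausdorff topology. Our main result is proved in §6.

**Theorem II** (= Theorems 6.3, 6.4 and Proposition 6.2). *For a subgroup $U'\subset U$ of finite index, the family induces a map $(L_0,\infty)\times\mathfrak a/U'\to\mathcal M$ with the following properties.*

1. *The map is open. For $L_1>L_0$ it is proper and finite-to-one on $\{L\ge L_1\}$, and the images of these sets form a fundamental system of neighborhoods of an end of $\mathcal M$.*
2. *There is $\epsilon>0$ with the following property. Any point of $\mathcal M$ joined to the family by a path along which $\mathrm{vol}<\epsilon\cdot\mathrm{diam}^7$ belongs to the family.*
3. *Assign $(M,\tilde g_{L,\tau})$ to $(L,\tau)$ and the flat orbifold $(\mathbb R^3/e^\tau A_0\mathbb Z^3)/\{\pm1\}$ to $(\infty,\tau)$, both rescaled to diameter one. The resulting geometric realization map*
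$$\Phi\colon (L_0,\infty]\times\mathfrak a/U'\to{\it CMet}_1$$
*is continuous.*
4. *A unit in $U'$ with real conjugates $\varepsilon_1,\varepsilon_2,\varepsilon_3$ has monodromy $\mathrm{diag}(1,\varepsilon_1^{-2},\varepsilon_2^{-2},\varepsilon_3^{-2})$ on $H^3(M,\mathbb R)$.*

Thus the boundary of this end maps onto a compact flat torus inside the K3 stratum $\mathcal M_{\rm K3}(b_1)$.

By Bochner's theorem, a compact simply connected Ricci-flat manifold has no parallel vector field. The same metrics show that this has no quantitative form in terms of the diameter, even on a fixed manifold.

**Theorem III** (= Theorem 6.5). *The first three eigenvalues of the Laplacian on 1-forms of $(M,\tilde g_{L,\tau})$ satisfy $0<\lambda_i\cdot\mathrm{diam}^2\le C/L$.*

## 2. Cubic fields and nilmanifolds

### 2.1 Setting

Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, except in sums over matrix entries. Constants $c,C$ do not depend on $L$ or $\tau$.

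**The cubic.** The function $t(t-4)^2$ has critical values $0$ and $256/27$. Its values at the positive integers are $9,8,3,0,5,24,\dots$. Hence our polynomial is irreducible and has three distinct positive roots $\kappa_i$.

We have $\sum\kappa_i=8$ and $\sum\kappa_j\kappa_k=16$. These give
$$\prod(\sqrt{\kappa_1}\pm\sqrt{\kappa_2}\pm\sqrt{\kappa_3})=\sum\kappa_i^2-2\sum\kappa_j\kappa_k=0 .$$
So we can choose $\rho_i=\pm\sqrt{\kappa_i}$ with
$$\sum\rho_i=0,\qquad \sum\rho_i^2=8. \tag{2.1}$$

Let $K$ be an integer matrix with this characteristic polynomial. Choose $A_0\in SL_3(\mathbb R)$ with $KA_0^T=A_0^T\kappa$. Here $\kappa$, like $\rho$ and $\mu$ below, is regarded as a diagonal matrix.

**The parameters.** For $a=(L,\tau)\in[1,\infty)\times\mathfrak a$, put
$$A=Le^\tau A_0,\qquad \mu=\sqrt{8\pi}\,L^{-3/2}\rho,\qquad B=\tfrac12L^3\mu A^{-T}=\sqrt{2\pi}\,L^{1/2}\rho\,e^{-\tau}A_0^{-T}.$$

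**The units.** Let $U$ consist of the $\gamma\in SL_3(\mathbb Z)$ for which $\gamma^T$ is a totally positive unit of $\mathbb Z[K]$. Then $A_0\gamma=\varepsilon(\gamma)A_0$, where the diagonal matrix $\varepsilon(\gamma)$ lists the conjugates of the unit. By Dirichlet's theorem, $\log\varepsilon$ embeds $U$ as a lattice in $\mathfrak a$.

Set $a\gamma=(L,\tau+\log\varepsilon(\gamma))$. Replacing $a$ by $a\gamma$ replaces $(A,B)$ by $(A\gamma,B\gamma^{-T})$. Therefore the lattices $L^{-1}A\mathbb Z^3$ and $L^{-1/2}B\mathbb Z^3$ stay in compact sets. This makes all our estimates uniform in $\tau$.

**The nilmanifold.** Give $N=\mathbb R^3\times\mathbb R^3$ the group law
$$(u,y)(u',y')=(u+u',\,y+y'-u\times u').$$
Let $\Gamma=\mathbb Z^3\times\mathbb Z^3$ and $P=\Gamma\backslash N$. Then $P$ is a principal 3-torus bundle over $T=\mathbb R^3_u/\mathbb Z^3$, with connection $\zeta=dy+u\times du$.

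The involution $\iota(u,y)=(-u,y)$ acts on $P$. So does $U$, by $(u,y)\mapsto(\gamma u,\gamma^{-T}y)$. Forms with $\iota^*\beta=\beta$ are called *even*, and those with $\iota^*\beta=-\beta$ are called *odd*.

Let $T^\circ$ be $T$ minus its eight 2-torsion points, which we call the *punctures*. Let $P^\circ$ be the preimage of $T^\circ$ in $P$.

### 2.2 The curvature form

Put $x=Au$ and $\eta=B\zeta$. Write $X_i=dx^j\wedge dx^k$ and $E_i=\eta^j\wedge\eta^k$. The definition of $B$ gives $A^T\mu B=4\pi K$ and
$$d\eta^i=\mu_iX_i,\qquad F_0:=-\sum_i\mu_i\,dx^i\wedge\eta^i=-4\pi\sum_{i,j}K_{ij}\,du^i\wedge\zeta^j. \tag{2.2}$$
In particular $F_0$ does not depend on $a$. By (2.1), $dF_0=64\pi L^{-3}dx^{123}$.

Give $T$ the metric $|dx|^2$, of volume $L^3$, and let $r$ be the distance to the nearest puncture. Solve
$$\sum_i\partial_i^2h=8\pi\sum_p\delta_p-64\pi L^{-3},$$
where $p$ runs over the punctures. This is possible because the right side has integral zero.

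The solution is even and invariant under 2-torsion translations. We can therefore normalize it so that $h+2/r$ vanishes at every puncture. Since $h_{(L,\tau)}(x)=L^{-1}h_{(1,\tau)}(x/L)$, we have
$$|\nabla^nh|\le C_nr^{-1-n},\qquad |\nabla^n(h+2/r)|\le C_nL^{-3}(1+r)^2\quad\text{for } r\le cL. \tag{2.3}$$

Put $V=1+h$. Then
$$F_a=*dh+F_0$$
is a closed odd 2-form on $P^\circ$.

### 2.3 Known results

Let $\mathcal H\to\mathbb R^3_\xi\setminus\{0\}$ be the circle bundle of degree 4 with a connection $\theta_0$ satisfying $d\theta_0=*d(-2/r)$. It has an involution $\iota_{\mathcal H}$ which covers $-1$ and sends $\theta_0$ to $-\theta_0$. The cross-section of $\mathcal H/\iota_{\mathcal H}$ is $Y=S^3/Q_8$. The class $\ell$ of the circle fiber has order 4 in the quaternion group $Q_8$.

**Fact 2.1** ([AH, GM]; see [SS, §1.4]). *The Atiyah–Hitchin manifold $\mathrm{AH}$ is a complete hyperkähler 4-manifold which deformation retracts onto $\mathbb{RP}^2$. Its end is identified with that of $\mathcal H/\iota_{\mathcal H}$, and $\ell$ generates $\pi_1(\mathrm{AH})=\mathbb Z/2$. With all derivatives, its Kähler forms satisfy*
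$$\omega_i^{\rm AH}=d\xi^i\wedge\theta_0+(1-2/r)\,d\xi^j\wedge d\xi^k+O(e^{-cr}).$$

The asymptotics are usually stated for the metric. The statement for the parallel forms follows by parallel transport along radial rays.

For a $G_2$-structure $\varphi$, write $\Theta(\varphi)=*_\varphi\varphi$. The structure is torsion-free if $\varphi$ and $\Theta(\varphi)$ are closed. For a small 3-form $\sigma$,
$$\Theta(\varphi+\sigma)=*\varphi+\tfrac43*\pi_1\sigma+*\pi_7\sigma-*\pi_{27}\sigma-\mathcal N(\sigma),$$
where $\mathcal N$ is a smooth fiberwise map vanishing to second order. Define the function $f_\sigma$ by $f_\sigma\varphi=\frac73\pi_1\sigma$.

**Fact 2.2** ([J, §§10.2–10.4]). *Let $M$ be a compact 7-manifold.*

1. *There is a universal $\epsilon_1>0$ with the following property. Let $\varphi$ be a closed $G_2$-structure and $\psi$ a 3-form with $d^*\psi=d^*\varphi$. Let $\sigma$ be an exact 3-form. Suppose that $|\psi|,|\sigma|\le\epsilon_1$ and*
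$$d^*\sigma=d^*\bigl((1+f_\sigma)\psi-*\mathcal N(\sigma)\bigr).$$
*Then $\varphi+\sigma$ is torsion-free.*
2. *A torsion-free $G_2$-structure has holonomy exactly $G_2$ if and only if $\pi_1(M)$ is finite.*
3. *The map $\varphi\mapsto[\varphi]$ is a local diffeomorphism from the space of torsion-free $G_2$-structures modulo isotopy to $H^3(M,\mathbb R)$.*

## 3. The model structure

### 3.1 The circle bundle

For $p\in\frac12\mathbb Z^3$, let $s_p=(2p,0)\circ\iota$. Explicitly,
$$s_p(u,y)=(2p-u,\ y+2p\times u).$$
Near $p$ we use the coordinates
$$\xi=A(u-p),\qquad z=B(y+p\times u)\in T_z:=\mathbb R^3/B\mathbb Z^3 .$$
In these coordinates
$$s_p(\xi,z)=(-\xi,z),\qquad \eta^i=dz^i+\tfrac12\mu_i(\xi\times d\xi)_i. \tag{3.1}$$

The closed form $F_a-*d(-2/r)$ is smooth near $\{0\}\times T_z$ and restricts to zero on it. Let $\alpha_p$ be its primitive given by the radial homotopy formula in $\xi$. Then $\alpha_p$ is odd, and
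$$\alpha_p=-\sum\mu_i\,\xi^i\,dz^i+(\text{a 1-form in }\xi).$$

**Definition 3.1.** An *admissible triple* for $a$ consists of a principal $\mathbb R/2\pi\mathbb Z$-bundle $Q\to P^\circ$, a connection $\theta$, and an involution of $Q$ covering $\iota$, again written $\iota$. We require that:

- $d\theta=F_a$ and $\iota^*\theta=-\theta$;
- over the torus above each $u$, the connection is gauge equivalent to $-4\pi\,u^TK\,dy$.

**Lemma 3.2.**

1. *Admissible triples exist. Any two are isomorphic by a map covering a translation in $y$, and there are finitely many such isomorphisms.*
2. *Near each puncture there are exactly two bundle isomorphisms*
$$(Q,\theta,\iota)\simeq(\mathcal H\times T_z,\ \theta_0+\alpha_p,\ \iota_{\mathcal H}\times\mathrm{id}).$$
*They differ by rotation through $\pi$.*
3. *Let $a_*=(1,0)$. One can take $(Q,\iota)$ independent of $a$, with $\theta_a=\theta_{a_*}+b_a$. Here $b_a$ is an odd 1-form on $T^\circ$, smooth in $a$ and of size $O(1/r)$ at the punctures.*

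*Proof.* We use that a circle bundle with connection is determined by its curvature and its holonomy along generators of $H_1$. The isomorphism is unique up to a constant rotation.

*Step 1: a bundle on the cover.* Let $O=\mathbb R^3_u\setminus\frac12\mathbb Z^3$, so that $O\times T^3_y$ is a $\mathbb Z^3$-cover of $P^\circ$. By (2.2),
$$F_a=F_1-d(4\pi u^TK\,dy)$$
for a closed 2-form $F_1$ on $O$. The period of $F_1$ around each missing point is $8\pi$. Hence $F_1$ is the curvature of a bundle $(Q_1,\theta_1)$ on the simply connected space $O$. Put
$$\hat Q=Q_1\times T^3_y,\qquad \theta=\theta_1-4\pi u^TK\,dy .$$

The map $s_p$ reverses the curvature and inverts the holonomy along the $y$-circles. It therefore has lifts $\hat s_p$ with $\hat s_p^*\theta=-\theta$. Any two lifts differ by a rotation, and so are conjugate by a rotation.

*Step 2: the local model.* Near $p$, the connections $\theta$ and $\theta_0+\alpha_p$ have the same curvature. Along the $y$-circles, $\alpha_p=-4\pi(u-p)^TK\,dy$. Since $2K^Tp\in\mathbb Z^3$, the holonomies also agree, so the two connections are isomorphic.

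Now $\iota_{\mathcal H}\times\mathrm{id}$ is a local lift of $s_p$, and it is an involution. The square of $\hat s_p$ is a constant rotation, so it can be computed near $p$. Hence every $\hat s_p$ is an involution. The only rotations commuting with it are those through $0$ and $\pi$, which proves (2).

*Step 3: descent.* Choose lifts $\hat s_0$ and $\hat s_{e_i/2}$, and put $t_i=\hat s_{e_i/2}\hat s_0$. Then $\hat s_0t_i\hat s_0=t_i^{-1}$. The map $t_it_j\hat s_0$ lifts $s_{(e_i+e_j)/2}$, so by Step 2
$$1=(t_it_j\hat s_0)^2=t_it_jt_i^{-1}t_j^{-1}.$$
Thus the $t_i$ commute. The quotient of $\hat Q$ by them, with the involution induced by $\hat s_0$, is an admissible triple. Every admissible triple arises in this way from a choice of the four lifts.

The translation $y\mapsto y+y_0$ of $\hat Q$ preserves $\theta$. Comparing the $dy$ terms in $\hat s_p^*\theta=-\theta$ shows that conjugation by this translation rotates $\hat s_p$ through $\pm8\pi\,p^TKy_0$. Conjugation by a rotation changes all lifts by the same angle. Since $K$ is invertible, $S^1\times T^3_y$ acts transitively on the choices of four lifts, with finite stabilizers. This proves (1).

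*Step 4: dependence on $a$.* The difference $F_a-F_{a_*}$ is a closed odd 2-form on $T^\circ$. It has size $O(r^{-2})$ and zero flux at each puncture, so it is a closed current on $T$. It is exact, because $-1$ acts trivially on $H^2(T)$. The Green operator of a fixed flat metric gives an odd primitive $b_a=O(1/r)$, which proves (3). ∎

### 3.2 A torsion-free structure away from the punctures

On $Q$ put $\omega_i=dx^i\wedge\theta+VX_i$, and define the even forms
$$\varphi^\circ_a=\eta^{123}-\sum\eta^i\wedge\omega_i,\qquad \Xi^\circ_a=V\,dx^{123}\wedge\theta-\sum E_i\wedge\omega_i .$$
Where $V>0$, these are the standard $G_2$ 3-form and its dual in the coframe $\eta^i,\ V^{1/2}dx^i,\ V^{-1/2}\theta$. The metric is
$$\sum(\eta^i)^2+V|dx|^2+V^{-1}\theta^2. \tag{3.2}$$

**Proposition 3.3.** *The forms $\varphi^\circ_a$ and $\Xi^\circ_a$ are closed on $Q$.*

*Proof.* Since $d\theta=*dV+F_0$,
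$$d\omega_i=-dx^i\wedge F_0=\mu_jX_k\wedge\eta^j-\mu_kX_j\wedge\eta^k. \tag{3.3}$$
Also $X_i\wedge\omega_i=dx^{123}\wedge\theta$, while $X_j\wedge\omega_i=X_k\wedge\omega_i=0$. It follows that each summand of $\Xi^\circ_a$ is closed, and that
$$d\varphi^\circ_a=(\mu_1+\mu_2+\mu_3)\Bigl(\sum X_i\wedge E_i-dx^{123}\wedge\theta\Bigr).$$
This vanishes by (2.1). ∎

**Remark 3.4.** This explains the choice of polynomial. The condition $\sum\kappa_i=8$ balances the charges of eight Atiyah–Hitchin spaces. The condition $\sum\kappa_j\kappa_k=16$ then makes $\varphi^\circ_a$ closed. Irreducibility makes $\mathfrak a/U$ compact.

## 4. Gluing and a priori estimates

### 4.1 Overview

There are three length scales. The circle has length about $2\pi$, the torus $T_z$ has size $L^{1/2}$, and the base has size $L$.

Near a puncture, the model differs from the product $\mathrm{AH}\times T_z$ by about $L^{-3/2}$, on a region of volume about $L^{3/2}$. The gluing error is therefore small in $L^2$ at the scale of the circle. This is enough, because the deformation argument depends neither on the diameter nor on a spectral gap.

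### 4.2 The approximate solution

Put $R=(\log L)^2$, and let $L>L_0$ with $L_0$ large. Write $\mathcal P=(L_0,\infty)\times\mathfrak a$.

A *marking* $m$ is a choice, at each of the eight punctures, of one of the two isomorphisms in Lemma 3.2(2). Since $\mathcal P$ is simply connected, a marking for one $a$ extends uniquely and continuously to all $a$.

Use $m$ to glue $\{r>R\}/\iota\subset Q/\iota$ to eight copies of $\{r<2R\}\times T_z\subset\mathrm{AH}\times T_z$. In $\mathrm{AH}$, the sublevel sets of $r$ are understood to contain the compact core. We call the overlaps the *necks*. The result is a compact manifold $M_{a,m}$, and these manifolds form a smooth fiber bundle over $\mathcal P$.

On $\mathrm{AH}\times T_z$ we have the torsion-free structure
$$\varphi^{\rm AH}=dz^{123}-\sum dz^i\wedge\omega_i^{\rm AH},\qquad \Xi^{\rm AH}=\Theta(\varphi^{\rm AH}).$$

**Proposition 4.1.** *On $M_{a,m}$ there are a closed $G_2$-structure $\varphi_a$ and a closed 4-form $\Xi_a$, smooth in $a$, with the following properties.*

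1. *They equal $(\varphi_a^\circ,\Xi^\circ_a)$ for $r\ge2R$ and $(\varphi^{\rm AH},\Xi^{\rm AH})$ for $r\le R$. On the necks they differ from the latter pair by at most $C_nR^{C_n}L^{-3/2}$ in $C^n$.*
2. *The metrics $g_a$ of $\varphi_a$ have injectivity radius at least $c$. Their curvature, the form $\varphi_a$, and all covariant derivatives of both are uniformly bounded.*
3. $\|\Theta(\varphi_a)-\Xi_a\|_{W^{6,2}}\le L^{-2/3}$.

*Proof.* On a neck, (2.3) and (3.1) show that $\eta-dz$, $\theta-\theta_0$ and $V-(1-2/r)$ are $O(RL^{-3/2})$, with all derivatives. The error $e^{-cR}$ of Fact 2.1 is smaller. So the same bound holds for the closed forms
$$\varphi^\circ_a-\varphi^{\rm AH}\qquad\text{and}\qquad\Xi^\circ_a-\Xi^{\rm AH}.$$

We show that both differences are exact. They are invariant under translations in $z$, so each can be written as $\sum_I\beta_I\wedge dz^I$ with closed forms $\beta_I$ on $[R,2R]\times Y$. The only $\beta_I$ of degree 0 is the coefficient of $dz^{123}$, and it vanishes. Since $Y$ is a rational homology sphere, it remains to integrate the $\beta_I$ of degree 3 over $Y$.

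The product forms have no such components. In the model forms, only terms containing $\theta_0$ contribute.

- For $\varphi^\circ_a$, the integral is a multiple of
$$\sum_i\mu_i\int_{S^2}(\xi\times d\xi)_i\wedge d\xi^i=2\,\mathrm{vol}(\text{ball})\sum_i\mu_i=0 .$$
- For $\Xi^\circ_a$, it is a combination of integrals $\int_{S^2}(\xi\times d\xi)_l\wedge d\xi^i$ with $l\ne i$. These vanish by Stokes' theorem.

Use $r/R$ to identify $[R,2R]\times Y$ with $[1,2]\times Y$. Take primitives of the $\beta_I$ by one fixed linear operator: integrate along the interval, and apply $d^*$ and the Green operator on $\{1\}\times Y$. The neck metric is comparable to a fixed metric up to powers of $R$. We thus obtain primitives $\lambda,\lambda'$ of the two differences, of size at most $C_nR^{C_n}L^{-3/2}$ in $C^n$.

Fix a cutoff function $\chi$ that equals $0$ near $1$ and $1$ near $2$. On the necks set
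$$\varphi_a=\varphi^{\rm AH}+d\bigl(\chi(r/R)\lambda\bigr),\qquad \Xi_a=\Xi^{\rm AH}+d\bigl(\chi(r/R)\lambda'\bigr).$$
This gives (1).

The necks have volume $O(R^3L^{3/2})$. So the norm in (3) is at most $CR^CL^{-3/4}$, which proves (3).

For (2), the systoles of $T$ and $T_z$ are at least $cL$ and $cL^{1/2}$. On $\{r\le2R\}$ the geometry is therefore locally close to that of $\mathrm{AH}\times\mathbb R^3$. On $\{r\ge R\}$, the quantities $V-1$, $d\eta^i$ and $d\theta$ tend to zero with all derivatives. There, balls of fixed radius converge smoothly to balls in the flat product $\mathbb R^6\times S^1$. ∎

### 4.3 Deformation to a torsion-free structure

**Proposition 4.2.** *For $L_0$ large there are smooth exact 3-forms $\sigma_a$ with $\|\sigma_a\|_{W^{6,2}}\le CL^{-2/3}$, such that $\tilde\varphi_a=\varphi_a+\sigma_a$ is torsion-free. They depend continuously on $a$ in $C^\infty$, and they are natural under isomorphisms of $(M_{a,m},\varphi_a,\Xi_a)$.*

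*Proof.* Define $\psi$ by $*\psi=\Theta(\varphi_a)-\Xi_a$. Then $d^*\psi=d^*\varphi_a$.

Let $\Pi$ be the $L^2$-orthogonal projection onto exact 3-forms. It satisfies
$$\|\Pi\beta\|_{L^2}\le\|\beta\|_{L^2},\qquad (d+d^*)\Pi\beta=d^*\beta .$$
By Proposition 4.1(2), local elliptic estimates hold with uniform constants and can be summed over a cover of bounded multiplicity. Hence $\Pi$ has norm at most $C$ on $W^{6,2}$. For the same reason, $W^{6,2}$ is a Banach algebra and embeds in $C^2$, with uniform constants.

It follows that
$$\sigma\longmapsto\Pi\bigl((1+f_\sigma)\psi-*\mathcal N(\sigma)\bigr)$$
is a contraction of the ball of radius $2CL^{-2/3}$ in $W^{6,2}$. Let $\sigma_a$ be its fixed point. It is exact and satisfies the equation of Fact 2.2(1).

Together with $d\sigma=0$, that equation is a small quasilinear perturbation of the elliptic system $d+d^*$. So $\sigma_a$ is smooth, with higher estimates that are locally uniform in $a$. By Fact 2.2(1), $\tilde\varphi_a$ is torsion-free. Continuity and naturality follow because the fixed point of a uniform contraction is unique and depends continuously on parameters. ∎

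We write $\tilde g_a$ for the metric of $\tilde\varphi_a$.

## 5. Topology

In this section we write $M_m$ for $M_{a,m}$.

### 5.1 The fundamental group

**Proposition 5.1.** *If two markings $m,m'$ differ at exactly one puncture, then $M_m$ or $M_{m'}$ is simply connected.*

*Proof.* The space $Q/\iota$ is a circle bundle over $P^\circ/\iota$, and $\pi_1(P^\circ/\iota)=\Gamma\rtimes\langle\iota\rangle$. Hence the fiber class $\ell$ generates a normal subgroup of $\pi_1(Q/\iota)$ with quotient $\Gamma\rtimes\langle\iota\rangle$.

By Fact 2.1, the kernel of $Q_8\to\pi_1(\mathrm{AH})$ is generated by an element $q\notin\langle\ell\rangle$. It satisfies $q^2=\ell^2$. By van Kampen's theorem, $\pi_1(M_m)$ is obtained from $\pi_1(Q/\iota)$ by killing one such element $q_p$ for each puncture. By (3.1), $q_p$ maps to a conjugate of $s_p$.

For $n\in\mathbb Z^3$, conjugation by $(n,0)$ sends $s_p$ to $s_{p+n}$. So the normal closure of the eight reflections contains $\iota=s_0$ and every $(n,0)=s_{n/2}s_0$. These elements generate $\Gamma\rtimes\langle\iota\rangle$, because
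$$(n,0)(n',0)(-n-n',0)=(0,-n\times n'). \tag{5.1}$$
Thus $\pi_1(M_m)$ is generated by $\ell$ and has order at most 2.

Changing the marking at a puncture $p_0$ composes the gluing with rotation through $\pi$. Since $\iota$ reverses the fibers, this replaces $q_{p_0}$ by $q_{p_0}\ell^{\pm1}$.

Suppose that both fundamental groups have order 2. We then get two homomorphisms $\pi_1(Q/\iota)\to\mathbb Z/2$, both nonzero on $\ell$. Their sum descends to a homomorphism
$$\delta\colon\Gamma\rtimes\langle\iota\rangle\to\mathbb Z/2 ,$$
and $\delta(s_p)\neq0$ for exactly one puncture $p$.

On the other hand, (5.1) shows that $n\mapsto\delta(s_{n/2})=\delta(n,0)+\delta(\iota)$ is a polynomial of degree at most 2 on $\mathbb F_2^3$. The values of such a polynomial sum to zero. This is a contradiction. ∎

### 5.2 Betti numbers

All cohomology has real coefficients. The superscripts $+$ and $-$ denote even and odd parts.

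**Proposition 5.2.** *We have $b_2(M_m)=0$ and $b_3(M_m)=4$. Restriction $H^3(M_m)\to H^3(Q)^+$ is injective. The three classes $[X_i\wedge\eta^i]$ are independent and lie in its image. For $l\ne i$, the class $[X_l\wedge\eta^i]$ vanishes in $H^3(Q)$.*

*Proof.* *Step 1: reduction to $Q$.* The compactly supported cohomology of $\mathrm{AH}$ is $\mathbb R$, in degree 4. The exact sequence of the pair therefore gives $H^2(M_m)=H^2(Q)^+$. It also identifies $H^3(M_m)$ with the classes in $H^3(Q)^+$ that vanish on the eight copies of $Y$.

*Step 2: the cohomology of $P^\circ$.* The space $H^1(T^\circ)=\langle dx^i\rangle$ is odd, and $H^3(T^\circ)=0$. We have $H^2(T^\circ)^+=\langle X_i\rangle$. An odd class in $H^2(T^\circ)$ is determined by its periods around the punctures.

In the Serre spectral sequence of $P^\circ\to T^\circ$, the differential is induced by $d\eta^i=\mu_iX_i$. It is injective on $\Lambda^n\langle\eta\rangle$ for $n\ge1$. Hence
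$$H^2(P^\circ)^+=0,\qquad H^3(P^\circ)^+=\frac{\langle X_l\wedge\eta^i\rangle}{\langle dE_i\rangle},\qquad H^4(P^\circ)^+=\frac{\langle X_l\wedge E_i\rangle}{\langle\sum\mu_iX_i\wedge E_i\rangle}.$$
Also $H^1(P^\circ)^-=\langle dx^i\rangle$. Every class in $H^2(P^\circ)^-$ is represented by
$$\beta=\sum_{i,l}c_{il}\,dx^i\wedge\eta^l+\beta',\qquad d\beta'=\Bigl(\sum\mu_ic_{ii}\Bigr)dx^{123},$$
where $\beta'$ is an odd 2-form on $T^\circ$.

*Step 3: degree two.* We use the Gysin sequence
$$H^{n-2}(P^\circ)^-\xrightarrow{F_a}H^n(P^\circ)^+\to H^n(Q)^+\to H^{n-1}(P^\circ)^-\xrightarrow{F_a}H^{n+1}(P^\circ)^+ .$$
Every 3-form on $T^\circ$ is exact, and so is its product with $\eta^i$. In the products below we may therefore replace $F_a$ by $F_0$. We have
$$dx^i\wedge F_0=\mu_kX_j\wedge\eta^k-\mu_jX_k\wedge\eta^j,\qquad dE_i=\mu_jX_j\wedge\eta^k-\mu_kX_k\wedge\eta^j .$$
Since $\mu_j^2\ne\mu_k^2$, these six forms are a basis of the span of the $X_l\wedge\eta^i$ with $l\ne i$.

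Thus $H^1(P^\circ)^-\to H^3(P^\circ)^+$ is injective, and $b_2=0$. Its cokernel has basis $[X_i\wedge\eta^i]$. These classes vanish on the copies of $Y$, whose images in $P^\circ/\iota$ are two-dimensional.

*Step 4: degree three.* It remains to find the classes $[\beta]$ which vanish on the eight spheres around the punctures and satisfy $[\beta\wedge F_0]=0$. By Stokes' theorem, the first condition means that $\sum\mu_ic_{ii}=0$ and that $\beta'$ is exact. So we may take $\beta'=0$.

For $l\neq i$, the coefficient of $X_l\wedge E_i$ in $\beta\wedge F_0$ is a nonzero multiple of $c_{il}$. Hence $c$ must be diagonal. The coefficient of $X_i\wedge E_i$ is $\mu_kc_{jj}+\mu_jc_{kk}$, so we need
$$\mu_kc_{jj}+\mu_jc_{kk}=t\mu_i\qquad(i=1,2,3)$$
for some $t\in\mathbb R$.

This system has determinant $2\mu_1\mu_2\mu_3\ne0$. By (2.1) its solution is $c=-t\cdot\mathrm{Id}$, which also satisfies $\sum\mu_ic_{ii}=0$. The solutions form a line, so $b_3=3+1=4$. ∎

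Fix a marking $m$ for which $M_m$ is simply connected. Trivialize the fiber bundle over $\mathcal P$, and call its fiber $M$. Proposition 4.2 and Fact 2.2(2) now give Theorem I.

**Theorem 5.3.** *The manifold $M$ is simply connected, with $b_2=0$ and $b_3=4$. The metrics $\tilde g_a$, $a\in\mathcal P$, form a continuous family with holonomy $G_2$.*

## 6. The end of the moduli space

### 6.1 Periods and monodromy

Let $\bar h(\tau)$ be the mean value of $h_{(1,\tau)}$. It is continuous and $U$-periodic, hence bounded. Put
$$w_i(a)=\bigl(L+\bar h(\tau)\bigr)e^{-2\tau_i}.$$
For $L_0$ large, $w$ is a homeomorphism from $\mathcal P$ onto an open subset of $\mathbb R^3$. Indeed, $w_1w_2w_3$ determines $L+\bar h(\tau)$, and then $w$ determines $\tau$ and $L$.

**Lemma 6.1.** *There is a basis $\Lambda_0,\dots,\Lambda_3$ of $H^3(M,\mathbb R)$, independent of $a$, such that*
$$[\tilde\varphi_a]=L^{3/2}\Bigl(\Lambda_0-\sum w_i(a)\Lambda_i\Bigr).$$

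*Proof.* We have $[\tilde\varphi_a]=[\varphi_a]$. By Proposition 5.2, it suffices to compute the class of $\varphi^\circ_a$ on $Q$.

Let a subscript $*$ refer to the parameter $a_*=(1,0)$. Then $dx^i=Le^{\tau_i}dx_*^i$ and $\eta^i=L^{1/2}e^{-\tau_i}\eta_*^i$. Hence
$$L^{-3/2}\varphi^\circ_a-\varphi^\circ_{a_*}=-\sum\eta^i_*\wedge\beta_i,\qquad \beta_i=dx_*^i\wedge b_a+\bigl(Le^{-2\tau_i}V_a-V_{a_*}\bigr)X_{*i}.$$

By (3.3), each $\beta_i$ is a closed form on $T^\circ$. It has size $O(1/r)$, so it is a closed current on $T$. It is therefore cohomologous to its mean value. The coefficient of $X_{*i}$ in that mean value is $w_i(a)-w_i(a_*)$.

The product of $\eta^i_*$ with an exact 2-form on $T^\circ$ is exact, because $H^3(T^\circ)=0$. The other coefficients of the mean value contribute nothing, by Proposition 5.2. This proves the formula, with $\Lambda_i=[X_{*i}\wedge\eta_*^i]$ and a fixed class $\Lambda_0$.

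Finally, $\Lambda_0$ has nonzero period on a $y$-torus, whereas $\Lambda_1,\Lambda_2,\Lambda_3$ vanish on it. So the four classes form a basis. ∎

Let $U'\subset U$ be the subgroup of those $\gamma$ for which there are isomorphisms
$$(M_{a\gamma,m},\varphi_{a\gamma},\Xi_{a\gamma})\simeq(M_{a,m},\varphi_a,\Xi_a)$$
depending continuously on $a\in\mathcal P$. By Proposition 4.2, these also identify $\tilde\varphi_{a\gamma}$ with $\tilde\varphi_a$.

**Proposition 6.2.** *The index of $U'$ in $U$ is at most $2^8$. The diffeomorphisms of $M$ attached to $\gamma\in U'$ fix $\Lambda_0$ and multiply $\Lambda_i$ by $\varepsilon_i(\gamma)^{-2}$.*

*Proof.* An element $\gamma\in U$ pulls back $dx$, $\eta$ and $h$ for the parameter $a$ to those for $a\gamma$. Since $\gamma^T$ commutes with $K$, it pulls back an admissible triple for $a$ to one for $a\gamma$.

By Lemma 3.2(1), after composing $\gamma$ with a translation in $y$, we can lift it to an isomorphism $(Q,\theta_{a\gamma},\iota)\to(Q,\theta_a,\iota)$. Such lifts form a finite covering of $\mathcal P$, so we can choose them continuously.

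Near the punctures, the lift preserves $\xi$ and $\alpha_p$, and it preserves $z$ up to translation. It therefore carries $m$ to some marking $m(\gamma)$. It extends to an isomorphism $M_{a\gamma,m}\simeq M_{a,m(\gamma)}$ preserving the forms of Proposition 4.1.

If $m(\gamma)=m(\gamma')$, then $\gamma'\gamma^{-1}\in U'$. There are $2^8$ markings, which bounds the index. The action on cohomology follows from Lemma 6.1, because $w_i(a\gamma)=\varepsilon_i(\gamma)^{-2}w_i(a)$. ∎

### 6.2 Geometric meaning of the boundary

**Theorem 6.3.** *The map $\Phi$ of Theorem II is continuous. Moreover, the ratio $v=\mathrm{vol}/\mathrm{diam}^7$ satisfies*
$$cL^{-5/2}\le v(\tilde g_a)\le CL^{-5/2}.$$

*Proof.* The map is continuous on $\{L<\infty\}$ and on $\{L=\infty\}$. It remains to prove convergence as $L\to\infty$, uniformly in $\tau$. Since $|\tilde g_a-g_a|\le CL^{-2/3}$, we may work with $g_a$.

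Map $\{r\ge2R\}$ to $T/\{\pm1\}$ by the projection. Map each of the eight remaining pieces to the corresponding singular point. By (3.2), the projection is a Riemannian submersion onto the metric $V|dx|^2$. By (2.3), $|V-1|\le C/R$ there. The fibers and the eight pieces have diameter $O(L^{1/2})$.

To compare distances, project paths and lift them horizontally, after arranging that they visit each piece at most once. This shows that the map has distortion $O(L/R+L^{1/2})=o(L)$. Its image is $2R$-dense. Hence $(M,L^{-2}g_a)$ converges to $(\mathbb R^3/e^\tau A_0\mathbb Z^3)/\{\pm1\}$, uniformly in $\tau$.

In particular the diameter is comparable to $L$. By (3.2), the volume is comparable to $L^3|\det B|$, hence to $L^{9/2}$. This gives the bounds on $v$. ∎

### 6.3 The family fills an end

**Theorem 6.4.** *Statements (1) and (2) of Theorem II hold.*

*Proof.* Let $\mathcal T$ be the space of torsion-free $G_2$-structures on $M$, modulo isotopy and positive scaling. A metric with holonomy $G_2$ determines its parallel $G_2$-structure up to sign. So $\mathcal M$ is the quotient of $\mathcal T$ by the mapping class group and $\pm1$, and the map $\mathcal T\to\mathcal M$ is open. Since diffeomorphisms act properly on metrics [Eb], $\mathcal M$ is Hausdorff.

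*Openness.* By Fact 2.2(3), the map from $\mathcal T$ to the sphere of rays in $H^3(M,\mathbb R)$ is a local homeomorphism. In particular $\mathcal M$ is locally compact. By Lemma 6.1, the composite of this map with $\mathcal P\to\mathcal T$ is $w$, read in an affine chart. Hence $\mathcal P\to\mathcal T$ is an open embedding. The induced map
$$e\colon\mathcal P/U'\to\mathcal M$$
is therefore open.

*Properness.* The function $v$ is positive and continuous on $\mathcal M$. By Theorem 6.3, $v\circ e\to0$ uniformly as $L\to\infty$. Since $\mathfrak a/U'$ is compact, $e$ is proper on $\{L\ge L_1\}$.

*Finite fibers.* It suffices to show that the fibers are discrete. Suppose that distinct parameters $a_n\to a$ all have the same image as $a$. Normalize the diameters to be one. Then $\tilde g_{a_n}=f_n^*\tilde g_a$ for some diffeomorphisms $f_n$.

By [Eb], a subsequence of the $f_n$ converges, so its members are eventually isotopic. Along this subsequence, the rays of the classes $[\tilde\varphi_{a_n}]$ eventually take at most two values. This contradicts the injectivity of $w$.

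*The end.* The set $e(\{L\ge L_1\})$ is closed, connected and noncompact. Since $e$ is open, its frontier lies in the compact set $e(\{L=L_1\})$. As $L_1\to\infty$, these sets leave every compact subset of $\mathcal M$. They therefore form a fundamental system of neighborhoods of one end. This proves (1).

For (2), fix $L_1$ and choose $\epsilon>0$ smaller than the infimum of $v\circ e$ on $\{L\le L_1\}$. Inside $\{v<\epsilon\}$, the image of $e$ coincides with $e(\{L\ge L_1\})$. It is thus both open and closed in $\{v<\epsilon\}$, which proves (2). ∎

### 6.4 Almost parallel vector fields

**Theorem 6.5.** *The first three eigenvalues of the Laplacian on 1-forms of $(M,\tilde g_a)$ satisfy $0<\lambda_i\le CL^{-3}$.*

Since the diameter is comparable to $L$, this is Theorem III.

*Proof.* The eigenvalues are positive because $b_1(M)=0$.

Extend each $\eta^i$ over $M$ by
$$dz^i+\tfrac12\chi(r/R)\,\mu_i(\xi\times d\xi)_i$$
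on the necks, and by $dz^i$ on $\{r\le R\}$. The three forms are pointwise almost orthonormal. We estimate their derivatives with respect to $g_a$.

- On $\{r\le R\}$ they are parallel.
- On the necks, $|\nabla\eta^i|\le CR^CL^{-3/2}$.
- On $\{r\ge2R\}$, let $Z_i$ be the vector field dual to $\eta^i$. Its flow preserves $dx$, $\eta$ and $V$, and $\mathcal L_{Z_i}\theta=\mu_i\,dx^i$. Thus $d\eta^i$ and $\mathcal L_{Z_i}g_a$ are both $O(L^{-3/2})$, and so is $\nabla\eta^i$.

The volume is comparable to $L^{9/2}$, so $\|\nabla\eta^i\|_{L^2}^2\le CL^{3/2}$. By Proposition 4.2, the Levi-Civita connections of $g_a$ and $\tilde g_a$ differ by $O(L^{-2/3})$ in $L^2$. The same bound therefore holds for $\tilde g_a$.

Each combination of the $\eta^i$ with unit coefficient vector has squared $L^2$-norm at least $cL^{9/2}$. Since $\tilde g_a$ is Ricci-flat, its Laplacian on 1-forms is $\nabla^*\nabla$. The min–max principle now gives the result. ∎

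## 7. Towards the general case

Theorem II compactifies one end of $\mathcal M$. It does not compactify the whole moduli space, and we do not know what happens to the family when $L$ is not large. We also do not know whether different values of $D$ give diffeomorphic manifolds.

**Problem 7.1.** Describe the connected component of $\mathcal M$ containing this end. Does it have a compactification to which $\Phi$ extends continuously?

## References

[AST] S. Andriolo, G. Shiu, H. Triendl, T. Van Riet, G. Venken, G. Zoccarato, *Compact G2 holonomy spaces from SU(3) structures*, arXiv:1811.00063.

[AH] M. Atiyah, N. Hitchin, *The Geometry and Dynamics of Magnetic Monopoles*, Princeton University Press, 1988.

[CHNP] A. Corti, M. Haskins, J. Nordström, T. Pacini, *$G_2$-manifolds and associative submanifolds via semi-Fano 3-folds*, Duke Math. J. 164 (2015).

[Eb] D. Ebin, *The manifold of Riemannian metrics*, Proc. Sympos. Pure Math. 15 (1970).

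[Fos] L. Foscolo, *ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface*, J. Differential Geom. 112 (2019).

[FHN1] L. Foscolo, M. Haskins, J. Nordström, *Complete noncompact $G_2$-manifolds from asymptotically conical Calabi–Yau 3-folds*, Duke Math. J. 170 (2021).

[FHN2] L. Foscolo, M. Haskins, J. Nordström, *Complete noncompact $G_2$-manifolds with ALC asymptotics*, arXiv:2604.14704.

[GM] G. Gibbons, N. Manton, *Classical and quantum dynamics of BPS monopoles*, Nuclear Phys. B 274 (1986).

[HM] J. Halverson, D. Morrison, *On gauge enhancement and singular limits in $G_2$ compactifications of M-theory*, arXiv:1507.05965.

[J] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press, 2000.

[JK] D. Joyce, S. Karigiannis, *A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi–Hanson spaces*, J. Differential Geom. 117 (2021).

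[KSTT] S. Kachru, M. Schulz, P. Tripathy, S. Trivedi, *New supersymmetric string compactifications*, arXiv:hep-th/0211182.

[KMPT] P. Kaste, R. Minasian, M. Petrini, A. Tomasiello, *Kaluza–Klein bundles and manifolds of exceptional holonomy*, arXiv:hep-th/0206213.

[Kov] A. Kovalev, *Twisted connected sums and special Riemannian holonomy*, J. Reine Angew. Math. 565 (2003).

[Lan] T. Langlais, *On the incompleteness of $G_2$-moduli spaces along degenerating families of $G_2$-manifolds*, arXiv:2405.02943.

[NK] *A gluing construction for nearly Kähler and nearly parallel $G_2$-structures*, arXiv:2612.29430.

[OO] Y. Odaka, Y. Oshima, *Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan–Shalen type*, arXiv:1810.07685.

[OT] Z. Ouyang, G. Tian, *Compactification of metric moduli space of K3 surfaces*, preprint, 2025.

[SS] B. Schroers, M. Singer, *$D_k$ gravitational instantons as superpositions of Atiyah–Hitchin and Taub–NUT geometries*, arXiv:2004.02759.

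[Sch] M. Schulz, *Calabi–Yau duals of torus orientifolds*, arXiv:hep-th/0412270.

[SZ] S. Sun, R. Zhang, *Collapsing geometry of hyperkähler 4-manifolds and applications*, Acta Math. 232 (2024).

[Th] O. Thakar, *Entropy-minimizing diffeomorphisms on a $G_2$-manifold*, arXiv:2602.07204.
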